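# A smoothing approach to the optimality of approximate message passing among first-order methods with linearly many iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we prove that the state evolution of Bayes approximate message passing (AMP) limits every algorithm that uses at most $cn$ adaptive matrix–vector products, where $n$ is the dimension and $c>0$ is a constant. The result holds for rank-one matrix estimation and for generalized linear models with Gaussian design. The computations between products are arbitrary. Earlier optimality theorems for first-order methods require Lipschitz updates and a number of iterations that does not grow with $n$. The linear order is best possible, since $n$ products reveal the matrix. Noiseless models are treated by smoothing the observations and proving estimates that are uniform in the smoothing parameter. Applications are given to compressed sensing and to weak recovery.

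**Key words.** approximate message passing, first-order method, smoothing, matrix–vector query complexity, state evolution

**AMS subject classifications.** 68Q17, 62F15, 90C26, 94A12

## 1. Introduction

We consider the estimation of a vector $\theta\in\mathbb R^n$ with independent and identically distributed (i.i.d.) entries, either from the matrix

$$M=\frac{\lambda}{n}\theta\theta^\top+W,\tag{1.1}$$

or from a matrix $X\in\mathbb R^{m\times n}$ and conditionally independent observations

$$y_i\sim \mathsf K(\,\cdot\mid (X\theta)_i),\qquad i=1,\dots,m.\tag{1.2}$$

Here $W$ and $X$ are Gaussian, $m=\lfloor\alpha n\rfloor$, and $\mathsf K$ is a Markov kernel on $\mathbb R$, which may be deterministic and discontinuous. These models include sparse principal component analysis, compressed sensing, phase retrieval and logistic regression.

The benchmark algorithm for both models is Bayes AMP [2, 9, 21]. Its asymptotic error is given by a scalar recursion called state evolution. For many parameter values, the recursion stops at an error strictly larger than that of the Bayes estimator [1, 11, 12]. This range is called the hard phase, because efficient algorithms are conjectured to do no better there.

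Celentano, Montanari and Wu [6] proved the conjecture for first-order methods with separable Lipschitz updates and a fixed number of iterations. Montanari and Wu [17] allowed nonseparable Lipschitz updates, again for a fixed number of iterations. Longer runs have been analyzed for AMP iterations themselves [13, 23]. For arbitrary adaptive matrix–vector products, Simchowitz, El Alaoui and Recht [24] obtained a lower bound of order $\log n$ for (1.1) with a spherical prior. Bounds of order $n$ are known for ill-conditioned least squares [5], but they do not concern the hard phase. There are also lower bounds for low-degree polynomials and statistical queries [7, 16, 25], which are different models of computation.

As far as we know, it has remained open whether a first-order method can beat Bayes AMP in the hard phase by running for a number of iterations that grows with $n$, or by using non-Lipschitz updates. Both features are common. One example is the smoothing steepest descent method of Zhang, Chen and Ma [27] for non-Lipschitz objectives, which uses line searches and drives a smoothing parameter to zero.

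In this paper, we answer this question in the negative for up to $cn$ iterations (Theorem 4.2). For noiseless observations, we borrow an idea of [27]: replace a singular object by a smoothed family, and return to the original problem through a one-sided consistency property. Smoothing enters twice.

* The information collected by an arbitrary method is compared with a Gaussian smoothing of $\theta$. We show that its smoothing parameter cannot decrease faster than under state evolution, up to an arbitrarily small error per iteration.
* Noiseless observations have no likelihood. We smooth them, bound the likelihood uniformly in the parameter, and let the parameter vanish.

The proof also uses Gaussian conditioning [2, 4], orthogonalized queries [17, 24], and a change of measure to control overlaps, as in [24]. The idea of a barrier that cannot be crossed is familiar from the study of Markov chains [3]. The new step is a covering argument. After $k$ iterations, the law of the responses is close to a product measure once $O(k)$ scalar amplitudes are frozen. Covering these amplitudes costs a factor $e^{O(k)}$, whereas violating state evolution has probability $e^{-\Omega(n)}$.

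Section 2 collects definitions and known facts. Section 3 introduces the smoothed model and compares it with product measures. Section 4 proves the main theorem, Section 5 gives two applications, and Section 6 discusses what remains open.

## 2. Preliminaries

We write $\|\cdot\|$ for the Euclidean norm and the operator norm, and $\varphi_s$ for the density of $N(0,sI_m)$. The letters $Z,Z_0,Z_1$ denote standard normal variables. We use standard concentration inequalities and covering bounds from [26].

The pairs $(\theta_l,v_l)$, $l\le n$, are i.i.d. copies of a real pair $(\Theta,V)$. The vector $v$ is side information known to the algorithm, and it may be constant. We assume that $\Theta$ is sub-Gaussian, that $\mathbb E\Theta^2=1$, and that $\Theta$ is not a function of $V$.

In (1.1), $W=(W_0+W_0^\top)/\sqrt{2n}$, where $W_0$ has i.i.d. $N(0,1)$ entries. In (1.2), $X$ has i.i.d. $N(0,1/n)$ entries. Both are independent of $(\theta,v)$. The law of $(\Theta,V)$, the kernel $\mathsf K$ and the numbers $\lambda,\alpha>0$ are fixed, and all constants may depend on them.

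**Definition 2.1** (First-order method). A first-order method is given $v$, a random seed and, in (1.2), the vector $y$. In round $j$ it proceeds as follows.

* In (1.1), it chooses $u_j\in\mathbb R^n$ and receives $Mu_j$.
* In (1.2), it chooses $u_j\in\mathbb R^n$ and receives $Xu_j$. It then chooses $b_j\in\mathbb R^m$ and receives $X^\top b_j$.

After $T$ rounds it outputs $\hat\theta\in\mathbb R^n$. Each choice, including the output, is an arbitrary Borel function of everything received so far.

Any sequence of $T$ products fits into $T$ rounds. For lower bounds we may fix the seed. If $T$ is smaller than the dimensions of the matrix, Gram–Schmidt orthogonalization also lets us assume that the method is *normalized*. This means that, for every sequence of responses, the $u_j$ are orthonormal, the $b_j$ are orthonormal, and a last vector $u_{T+1}$ is chosen with $\hat\theta\in\operatorname{span}(u_1,\dots,u_{T+1})$. Let $P_j$ and $Q_j$ be the orthogonal projections onto $\operatorname{span}(u_1,\dots,u_j)$ and $\operatorname{span}(b_1,\dots,b_j)$.

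**Definition 2.2** (State evolution). For $t\ge0$ and $\rho\in[0,1)$, let

$$q(t)=\mathbb E\big[\mathbb E[\Theta\mid V,\sqrt t\,\Theta+Z_0]^2\big],\qquad \Psi(\rho)=\frac{\mathbb E\big[\mathbb E[Z_1\mid Y,Z_0]^2\big]}{1-\rho}.$$

Here $(\Theta,V),Z_0,Z_1$ are independent, $Z=\sqrt\rho\,Z_0+\sqrt{1-\rho}\,Z_1$, and $Y\sim\mathsf K(\cdot\mid Z)$. Put $\Lambda(\rho)=\lambda^2\rho$ for (1.1) and $\Lambda(\rho)=\alpha\Psi(\rho)$ for (1.2). With $S=q\circ\Lambda$, define

$$\rho_1=q(0),\qquad \rho_{k+1}=S(\rho_k),\qquad \rho_*=\inf\{\rho\in[0,1):S(\rho)<\rho\},$$

where the infimum of the empty set is $1$.

We use the following fact from [10], applied conditionally on $O$. If $\xi$ has finite moments of all orders and $Z_0$ is independent of $(\xi,O)$, then for $t\ge0$,

$$\frac{d}{dt}\,\mathbb E\operatorname{Var}(\xi\mid O,\sqrt t\,\xi+Z_0)=-\mathbb E\big[\operatorname{Var}(\xi\mid O,\sqrt t\,\xi+Z_0)^2\big].\tag{2.1}$$

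**Proposition 2.3.** *The following statements hold.*

*(i) The function $q$ is continuous, strictly increasing and less than $1$. The function $\Lambda$ is continuous and nondecreasing.*

*(ii) The sequence $\rho_k$ is nondecreasing, with limit $\rho_\infty\le\rho_*$. If $\Lambda(q(0))>0$, then $\rho_\infty=\rho_*$ for all but countably many values of $\lambda$ or $\alpha$.*

*(iii) If Gaussian side information of strength $\tau$ is added, so that $q$ becomes $q(\cdot+\tau)$, then the corresponding $\rho_\infty$ tends to $\rho_*$ as $\tau\downarrow0$.*

*Proof.* At finite $t$, the posterior of $\Theta$ is equivalent to its law given $V$. Hence $q<1$, and (2.1) gives the other claims about $q$. Next,

$$(1-\rho)^2\Psi(\rho)=1-\rho-\mathbb E\operatorname{Var}(Z\mid Y,Z_0).\tag{2.2}$$

Since $Z_0$ is a Gaussian observation of $Z$ with signal-to-noise ratio $\rho/(1-\rho)$, continuity follows from (2.1).

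For monotonicity, write $Z=B_1$ for a Brownian motion $B$. The process $(B_1-B_\rho)/(1-\rho)$ is a martingale for the filtration generated by $Z$, $Y$ and $(B_s)_{s\le\rho}$. Its conditional expectation given $Y$ and $(B_s)_{s\le\rho}$ is therefore a martingale, and its second moment is $\Psi(\rho)$. This proves (i).

By (i) and $S\ge q(0)$, the sequence $\rho_k$ increases to $\rho_\infty=\inf\{\rho:S(\rho)\le\rho\}$. Suppose that $\Lambda(q(0))>0$. Increasing the parameter makes $S(\rho)>\rho$ at every $\rho$ below the old value of $\rho_*$. The intervals $(\rho_\infty,\rho_*)$ for different parameters are thus disjoint, which proves (ii).

Adding side information also makes $S(\rho)>\rho$ on $[0,\rho_*)$. On the other hand, a strict inequality $S(\rho)<\rho$ persists for small $\tau$. This proves (iii). ∎

**Example 2.4.** Suppose $V$ is constant, and let $e^{-f_\mu}$ be the density of $\Theta+\sqrt\mu\,Z_0$. Tweedie's formula gives $\mathbb E[\Theta\mid\Theta+\sqrt\mu\,Z_0=x]=x-\mu f_\mu'(x)$. The denoising step of Bayes AMP is therefore a gradient step on a smoothed penalty, with smoothing parameter $\mu=1/\Lambda(\rho_k)$. Under the regularity assumptions of [6, 17], Bayes AMP with $k$ rounds satisfies $\|\hat\theta-\theta\|^2/n\to1-\rho_{k+1}$. This fact shows that our bounds are sharp, and it is not used in their proofs.

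The next statement is the Gaussian conditioning lemma [2, 4, 24]. It follows by induction, because each new product splits the unobserved Gaussian part into two independent orthogonal components.

**Proposition 2.5.** *Let a matrix $A$ with i.i.d. $N(0,1)$ entries be multiplied adaptively on both sides. Let $P$ and $Q$ project onto the spans of the right and left multipliers. Given all the products, $(I-Q)A(I-P)$ has the law of $(I-Q)A'(I-P)$, where $A'$ is an independent copy of $A$. The same holds for $W$ with $Q=P$.*

**Proposition 2.6** ([22, Theorem 1.1]). *Let $x$ have independent coordinates with densities bounded by $D$. Its orthogonal projection onto any $k$-dimensional subspace has density at most $(CD)^k$, where $C$ is an absolute constant. Consequently, if $A$ has $k$ independent rows, then $Ax$ has density at most $(CD)^k\det(AA^\top)^{-1/2}$.*

## 3. The smoothed model and comparison with product measures

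In this section, we smooth the observations in (1.2) and compute the joint density of the signal and the responses. We then compare this density with product densities.

### 3.1. Smoothing and sub-consistency

**Definition 3.1** (Smoothed model). For $\mu>0$, let $z=X\theta+\sqrt\mu\,\xi$ with an independent $\xi\sim N(0,I_m)$, and draw $y_i\sim\mathsf K(\cdot\mid z_i)$. We denote the resulting law by $\mathbb P_\mu$, and the law of (1.2) by $\mathbb P_0$.

Equivalently, $\mathsf K$ is replaced by $\mathsf K_\mu(\cdot\mid x)=\mathbb E\,\mathsf K(\cdot\mid x+\sqrt\mu\,Z_0)$. Put

$$\chi(\mu)=\mathbb E\,\chi^2\big(\mathsf K(\cdot\mid\sqrt2Z)\,\big\|\,\mathsf K_\mu(\cdot\mid\sqrt2Z)\big).$$

For (1.2), we require either the prior or the observations to have some continuity.

**Assumption 3.2.** At least one of the following holds.

* **(A)** There is a $\{0,1\}$-valued variable $J$, jointly distributed with $(\Theta,V)$, such that $p:=\mathbb P(J=1)>0$ and, given $V$ and $J=1$, the variable $\Theta$ has a density bounded by a constant $D$.
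* **(B)** $\chi(\mu)\to0$ as $\mu\downarrow0$.

Under (A), we attach a label $J_l$ to each pair $(\theta_l,v_l)$, so that the triples are i.i.d. Otherwise we set $J_l=0$.

**Example 3.3.** If $V$ is constant, (A) says that the law of $\Theta$ has a nonzero absolutely continuous part. It puts no restriction on $\mathsf K$.

Condition (B) puts no restriction on the prior. It holds if $\mathsf K(\cdot\mid x)=N(f(x),\sigma^2)$ with $\sigma>0$ and $f$ Lipschitz with constant $L$. Indeed, Jensen's inequality gives $1+\chi(\mu)\le\mathbb E\exp(L^2\mu Z^2/\sigma^2)$. For logistic regression, it gives $1+\chi(\mu)\le\mathbb E\exp(\sqrt\mu\,|Z|)$.

The following one-sided statement plays the role that gradient sub-consistency plays in [27].

**Proposition 3.4** (Sub-consistency). *Fix $n$, $T$ and $\Delta>0$. For $\mu\ge0$, let $\pi_\mu$ be the supremum, over methods with $T$ rounds, of*

$$\mathbb P_\mu\big(\|\hat\theta-\theta\|^2<\Delta,\ \ n/2\le\|\theta\|^2\le2n\big).$$

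*Then (i) $\pi_0\le\liminf_{\mu\downarrow0}\pi_\mu$, and (ii) $\pi_0\le e^{m\chi(\mu)}\sqrt{\pi_\mu}$ whenever $\chi(\mu)<\infty$.*

*Proof.* (i) A deterministic method consists of $2T+1$ Borel maps between Euclidean spaces. Apply the theorems of Lusin and Tietze to each map, using the law of its input under $\mathbb P_0$. This gives a method with continuous maps whose run agrees with the original one outside an event of arbitrarily small $\mathbb P_0$-probability. It thus suffices to treat methods for which $\hat\theta$ is continuous in $(v,X,y)$.

Fix $(\theta,v)$ with $\theta\ne0$, and let $s=\|\theta\|^2/n+\mu$. Then $z$ has density $\varphi_s$. Given $(z,y)$, the matrix $X$ has the law of

$$\frac{z\theta^\top}{ns}+X'\Big(I-\frac{\theta\theta^\top}{ns}\Big)^{1/2},$$

where $X'$ is an independent copy of $X$. As $\mu\downarrow0$, the law of $(z,y)$ converges in total variation and the displayed matrix converges pointwise. Hence the conditional law of $(X,y)$ converges weakly to that under $\mathbb P_0$. The set $\{\|\hat\theta-\theta\|^2<\Delta\}$ is open in $(X,y)$, so the portmanteau theorem and Fatou's lemma prove (i).

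(ii) Given $\theta$ with $n/2\le\|\theta\|^2\le2n$, the entries of $X\theta$ are i.i.d. Their density is at most twice that of $N(0,2)$. The conditional second moment of $d\mathbb P_0/d\mathbb P_\mu$ under $\mathbb P_\mu$, as laws of $(\theta,v,X,y)$, is therefore at most $(1+2\chi(\mu))^m$. The Cauchy–Schwarz inequality proves (ii). ∎

### 3.2. The density of the responses

Fix $\mu>0$ and a deterministic normalized method. Define

$$\beta_j=\frac{\langle u_j,\theta\rangle}{\sqrt n},\qquad \theta^{(j)}=(I-P_j)\theta,\qquad s_j=\frac{\|\theta^{(j)}\|^2}{n}+\mu.$$

Note that $s_j=s_{j-1}-\beta_j^2$.

**Proposition 3.5.** *After enlarging the probability space of the smoothed model, there are vectors $g_j\in\mathbb R^m$ and $h_j\in\mathbb R^n$ such that, with*

$$\zeta_j=\frac1{s_j}\Big(z-\sum_{i\le j}\beta_ig_i\Big),\qquad a_j=\frac{\langle b_j,\zeta_j\rangle}{\sqrt n},$$

*the following statements hold.*

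*(i) The vector $u_j$ is a Borel function of $v$, $y$ and $(g_i,h_i)_{i<j}$. The vector $b_j$ is a Borel function of these and $g_j$.*

*(ii) Given $(\theta,v,J,z,y)$ and the preceding vectors in the list $g_1,h_1,g_2,h_2,\dots$,*

$$g_j\sim N\Big(\beta_j\zeta_{j-1},\frac{s_j}{s_{j-1}}I\Big),\qquad h_j\sim N\Big(a_j\theta,\ I-\frac{\theta^{(j)}\theta^{(j)\top}}{ns_j}\Big).\tag{3.1}$$

*(iii) Let $\ell\in\{k-1,k\}$ with $\ell\ge0$. Put $G=(g_1,\dots,g_k)$, $H=(h_1,\dots,h_\ell)$, $\beta=(\beta_j)_{j\le k}$ and $a=(a_j)_{j\le\ell}$. Let $\nu$ be the measure formed from the law of $(\theta,v,J)$, Lebesgue measure for $z$, the kernel $\mathsf K^{\otimes m}(dy\mid z)$, and standard Gaussian measures for $G$ and $H$. Then $(\theta,v,J,z,y,G,H)$ has $\nu$-density*

$$F=\varphi_{s_k}(z-G\beta)\,\exp\Big(\langle\theta,Ha\rangle-\tfrac12\|a\|^2\|\theta\|^2\Big)\,R,\tag{3.2}$$

*where*

$$R=\prod_{j\le\ell}\sqrt{\frac{s_j}{\mu}}\,\exp\Big(-\frac{e_j^2}{2\mu}\Big),\qquad e_j=\frac{\langle h_j-a_j\theta,\theta^{(j)}\rangle}{\sqrt n}.$$

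*Proof.* Condition on $(\theta,v,J)$. The matrix $X^+=(\sqrt nX,\xi)$ is standard Gaussian. Put $w_j=(\theta^{(j)}/\sqrt n,\sqrt\mu)\in\mathbb R^{n+1}$, and identify $u_i$ with $(u_i,0)$. Then

$$\|w_j\|^2=s_j,\qquad X^+w_j=z-XP_j\theta.$$

Regard $z=X^+w_0$ as an initial product. After $u_j$ has been used, the right multipliers span a space with orthogonal basis $u_1,\dots,u_j,w_j$.

The component of $u_j$ in the preceding span is $(\beta_j/s_{j-1})w_{j-1}$. Its remaining component has squared norm $s_j/s_{j-1}$. Proposition 2.5 therefore gives the conditional laws

$$\sqrt n(I-Q_{j-1})Xu_j\sim N\Big(\frac{\beta_j}{s_{j-1}}(I-Q_{j-1})(z-XP_{j-1}\theta),\ \frac{s_j}{s_{j-1}}(I-Q_{j-1})\Big),$$

$$\sqrt n(I-P_j)X^\top b_j\sim N\Big(\frac{\langle b_j,z-XP_j\theta\rangle}{\sqrt n\,s_j}\,\theta^{(j)},\ I-P_j-\frac{\theta^{(j)}\theta^{(j)\top}}{ns_j}\Big).$$

Using fresh randomness, define $g_j$ by adding a sample of $N(\beta_jQ_{j-1}\zeta_{j-1},(s_j/s_{j-1})Q_{j-1})$ to the first vector. Define $h_j$ by adding a sample of $N(a_jP_j\theta,P_j)$ to the second. These samples reveal nothing further about $X^+$.

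Since $g_i-\sqrt nXu_i$ lies in the range of $Q_{i-1}$, the difference $s_j\zeta_j-(z-XP_j\theta)$ lies in the range of $Q_{j-1}$. This proves (ii). The components $Q_{j-1}Xu_j$ and $P_jX^\top b_j$ are determined by earlier responses. All responses can thus be reconstructed from $v$, $y$ and the $g_i,h_i$, which proves (i).

By Bayes' rule, the density of $g_j$ in (3.1) relative to the standard Gaussian measure is $\varphi_{s_j}(s_j\zeta_j)/\varphi_{s_{j-1}}(s_{j-1}\zeta_{j-1})$. These factors telescope with the density $\varphi_{s_0}(z)$ of $z$. The covariance of $h_j$ has determinant $\mu/s_j$ and inverse $I+\theta^{(j)}\theta^{(j)\top}/(n\mu)$. This gives the other factors in (3.2). ∎

**Remark 3.6.** Model (1.1) needs no smoothing of the observations. Put $a_j=\lambda\beta_j$. By Proposition 2.5, the vector $\sqrt n(I-P_{j-1})Mu_j$ has the conditional law of $(I-P_{j-1})h_j+\xi_ju_j$, where $h_j\sim N(a_j\theta,I)$ and $\xi_j\sim N(0,1)$ is independent. The component $P_{j-1}Mu_j$ is known by symmetry. The method can thus be simulated from the $h_j$, with the $\xi_j$ included in its seed. Formula (3.2) then holds with $R=1$ and with $z,y,G$ and the first factor deleted. All arguments below apply to (1.1) with these deletions.

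### 3.3. Comparison with product measures

We first show that a subspace of small dimension captures little more of a random vector than its conditional mean does.

**Lemma 3.7.** *For $\kappa,\varepsilon>0$ there is $c=c(\kappa,\varepsilon)>0$ with the following property. Let $(x_i,O_i)$, $i\le N$, be i.i.d., with $\mathbb E\exp(x_1^2/\kappa^2)\le2$. Put $\varrho=\|\mathbb E[x_1\mid O_1]\|_{L^2}$. Let $\Pi$ be an orthogonal projection of rank at most $d$, determined by the $O_i$ and by randomness independent of all the pairs. Then*

$$\mathbb P\big(\|\Pi x\|\ge\sqrt N(\varrho+\varepsilon)\big)\le3\cdot5^de^{-cN}.$$

*Proof.* Choose $L=L(\kappa,\varepsilon)$ with $\mathbb E[x_1^2;|x_1|>L]\le(\varepsilon/8)^2$. Let $x_i'=x_i\mathbf 1_{\{|x_i|\le L\}}$ and $f_i=\mathbb E[x_i'\mid O_i]$. Then $\|f_1\|_{L^2}\le\varrho+\varepsilon/8$, and

$$\|\Pi x\|\le\|x-x'\|+\|f\|+\|\Pi(x'-f)\|.$$

By the inequalities of Bernstein and Hoeffding, the first two terms are at most $\varepsilon\sqrt N/4$ and $(\varrho+\varepsilon/4)\sqrt N$, except with probability $2e^{-cN}$.

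Now condition on the $O_i$ and the extra randomness. The coordinates of $x'-f$ are independent and centered, and each lies in an interval of length $2L$. The unit sphere of the range of $\Pi$ has a $1/2$-net with at most $5^d$ points. By Hoeffding's inequality, the third term is at least $\varepsilon\sqrt N/2$ with probability at most $5^d\exp(-\varepsilon^2N/(32L^2))$. ∎

Fix $\bar\rho\in(0,1)$, $\bar t>0$ and a small $\delta>0$. Let

$$\mathcal I_0=\{1,\dots,\lfloor\delta^2n\rfloor\},\qquad \mathcal I=\{l\in\mathcal I_0:J_l=1\}.$$

Let $\theta'$ be $\theta$ with its coordinates in $\mathcal I_0$ set to zero. These coordinates are reserved for integrating the factor $R$, which becomes singular as $\mu\downarrow0$. Let $\Omega$ be the event that

$$\big|\|\theta\|^2/n-1\big|\le\delta,\qquad \|\theta-\theta'\|^2\le2\delta^2n,$$

and, under (A), that $|\mathcal I|\ge p\delta^2n/2$. Bernstein's inequality gives $\mathbb P(\Omega^c)\le e^{-c(\delta)n}$ for large $n$.

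Take $\delta$-nets of the balls $\{\|\beta\|^2\le\bar\rho\}\subset\mathbb R^k$ and $\{\|a\|^2\le\bar t\}\subset\mathbb R^\ell$, with at most $(1+2/\delta)^k$ and $(1+2\sqrt{\bar t}/\delta)^\ell$ points. For a pair $(\beta^\circ,a^\circ)$ of net points, put $s^\circ=1-\|\beta^\circ\|^2$. Let $\mathbb P^\circ$ be the probability measure with $\nu$-density

$$F^\circ=\varphi_{s^\circ}(z-G\beta^\circ)\exp\Big(\langle\theta',Ha^\circ\rangle-\tfrac12\|a^\circ\|^2\|\theta'\|^2\Big).$$

Under $\mathbb P^\circ$, we have

$$z=G\beta^\circ+\sqrt{s^\circ}\,\xi^\circ,\qquad H=\theta'a^{\circ\top}+H^\circ,\tag{3.3}$$

where $G,\xi^\circ,H^\circ$ are independent standard Gaussian arrays, independent of $(\theta,v,J)$. In particular, $(z,y,G)$ is independent of $(\theta,v,J,H)$. The vectors $u_j,b_j$ are defined under $\mathbb P^\circ$ by the functions in Proposition 3.5(i).

Let $\Xi=n+\|z\|^2+\|G\|^2+\|H\|^2$. By (3.3) and the tail bound for the norm of a Gaussian matrix, there are $\kappa_0,C_0>0$, independent of $\delta$ and of the net points, such that

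$$\mathbb E^\circ e^{\kappa_0\Xi}\le e^{C_0n}\qquad\text{for }k\le n.\tag{3.4}$$

**Proposition 3.8.** *There are $\delta_0,C_1>0$, depending on $\bar\rho$ and $\bar t$, such that for $0<\mu\le\delta\le\delta_0$ there is $C_2\ge1$ with the following property.*

*Let $k+1\le n/C_2$. For each pair of net points, let $E^\circ$ be an event determined by $(\theta',v,z,y,G,H)$. Let $E$ be the event that $\Omega$ holds, that $\|\beta\|^2\le\bar\rho$ and $\|a\|^2\le\bar t$, and that $E^\circ$ holds for some pair with $\|\beta-\beta^\circ\|\le\delta$ and $\|a-a^\circ\|\le\delta$. Then*

$$\mathbb P_\mu(E)\le e^{C_1\delta n+C_2k}\,\max_{(\beta^\circ,a^\circ)}\mathbb P^\circ(E^\circ)^{1/4}.$$

*The constants do not depend on the method. Under (A), and for model (1.1), $C_2$ does not depend on $\mu$.*

*Proof.* Fix a pair of net points and work on the corresponding part of $E$. We have $|s_k-s^\circ|\le4\delta$ and $s^\circ\ge1-\bar\rho$. For $\delta\le(1-\bar\rho)/8$, it follows that

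$$\log\frac{\varphi_{s_k}(z-G\beta)}{\varphi_{s^\circ}(z-G\beta^\circ)}\le C\delta\,(n+\|z\|^2+\|G\|^2).$$

Moreover,

$$\langle\theta,Ha\rangle-\langle\theta',Ha^\circ\rangle\le\|H\|\big(\|\theta-\theta'\|\sqrt{\bar t}+\delta\|\theta\|\big)\le C\delta\,(n+\|H\|^2),$$

and $\|a^\circ\|^2\|\theta'\|^2-\|a\|^2\|\theta\|^2\le C\delta n$. Therefore

$$F\le e^{C\delta\Xi}\,R\,F^\circ,\tag{3.5}$$

with $C$ independent of $\delta$ and $\mu$. If $4C\delta\le\kappa_0$, then (3.4) and Jensen's inequality give

$$\big(\mathbb E^\circ e^{4C\delta\Xi}\big)^{1/4}\le e^{CC_0\delta n/\kappa_0}.\tag{3.6}$$

On $\Omega$ we have $s_j\le3$, so $R\le(3/\mu)^{k/2}$. Integrate (3.5), apply Hölder's inequality and sum over the nets. This proves the claim with $C_2$ depending on $\mu$. For (1.1), $R=1$ and there is no such dependence.

Now assume (A) in model (1.2). Let $B=(b_1,\dots,b_\ell)$, and let $A$ be the $\ell\times n$ matrix with rows

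$$A_j=\frac1{\sqrt n}\Big((I-P_j)h_j+\sum_{i\le j}\langle b_j,g_i\rangle u_i\Big).$$

Both matrices are functions of $(v,y,G,H)$. From $\|\theta^{(j)}\|^2=n(s_j-\mu)$ and the definition of $a_j$, we obtain

$$e_j=\langle A_j,\theta\rangle-\langle b_j,z\rangle+\mu\sqrt n\,a_j.$$

Thus $\sum_je_j^2\ge\frac12\|A\theta-B^\top z\|^2-\mu^2n\bar t$ on $E$. Consequently, on $E$,

$$R\le\bar R:=\mathbf 1_{\{|\mathcal I|\ge p\delta^2n/2\}}\;e^{\delta n\bar t/2}\Big(\frac3\mu\Big)^{\ell/2}\exp\Big(-\frac{\|A\theta-B^\top z\|^2}{4\mu}\Big).$$

Under $\mathbb P^\circ$, condition on all variables except $(\theta_l)_{l\in\mathcal I}$. This determines $A$, $B$, $z$, $\Xi$ and the occurrence of $E^\circ$. By (3.3), the remaining coordinates are independent with densities at most $D$. Let $A_{\mathcal I}$ consist of the columns of $A$ indexed by $\mathcal I$. Proposition 2.6 and the identity $\int_{\mathbb R^\ell}e^{-\|x\|^2/(4\mu)}dx=(4\pi\mu)^{\ell/2}$ bound the conditional expectation of $\bar R$ by

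$$\mathbf 1_{\{|\mathcal I|\ge p\delta^2n/2\}}\;e^{\delta n\bar t/2}\,(C'D)^\ell\det(A_{\mathcal I}A_{\mathcal I}^\top)^{-1/2},\tag{3.7}$$

where $C'$ is absolute. The smoothing parameter has cancelled.

It remains to control the determinant. It is the product of the squared distances from each row of $A_{\mathcal I}$ to the span of the preceding rows. Let $\Pi_j$ project onto the vectors that are supported on $\mathcal I$ and orthogonal to $u_1,\dots,u_j,A_1,\dots,A_{j-1}$. Its rank is at least $|\mathcal I|-2k$. The $j$th distance is at least $\|\Pi_jA_j\|=\|\Pi_jh_j\|/\sqrt n$.

Under $\mathbb P^\circ$, given $(\theta,v,J,z,y,G,h_1,\dots,h_{j-1})$, the projection $\Pi_j$ is fixed and the restriction of $h_j$ to $\mathcal I$ is standard Gaussian. The reciprocal of a chi-square variable with $d>2$ degrees of freedom has mean $1/(d-2)$. If $2k+2\le p\delta^2n/4$, successive conditioning gives

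$$\mathbb E^\circ\Big[\mathbf 1_{\{|\mathcal I|\ge p\delta^2n/2\}}\det(A_{\mathcal I}A_{\mathcal I}^\top)^{-1}\Big]\le\Big(\frac4{p\delta^2}\Big)^\ell.\tag{3.8}$$

In $\mathbb E^\circ[\mathbf 1_{E^\circ}e^{C\delta\Xi}\bar R]$, replace $\bar R$ by (3.7) and apply Hölder's inequality with exponents $4,4,2$. Using (3.6) and (3.8) and summing over the nets completes the proof. ∎

## 4. Optimality of Bayes approximate message passing

In this section, we follow the two quantities

$$r_k=\frac{\|P_k\theta\|^2}{n}=\sum_{j\le k}\beta_j^2,\qquad t_k=\sum_{j\le k}a_j^2,\qquad r_0=t_0=0.$$

The first is the part of the signal that the method has found. In view of (3.3), $1/t_k$ is the smoothing parameter at which the method effectively observes $\theta$. Both obey state evolution as an inequality.

**Proposition 4.1.** *Fix $\bar\rho\in(0,1)$ and $\bar t,\varepsilon>0$. There are $\delta,c_0>0$ such that, for each $\mu\in(0,\delta]$, there are $c,n_0>0$ with the following property. Let $n\ge n_0$, and take a normalized method with $T\le cn$ rounds. With $\mathbb P_\mu$-probability at least $1-e^{-c_0n}$,*

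$$r_k\le\bar\rho,\ \ t_k\le\bar t\quad\Longrightarrow\quad\sqrt{r_{k+1}}\le\sqrt{q(t_k)}+\varepsilon\qquad(0\le k\le T),\tag{4.1}$$

$$r_k\le\bar\rho,\ \ t_{k-1}\le\bar t\quad\Longrightarrow\quad\sqrt{t_k}\le\sqrt{\Lambda(r_k)}+\varepsilon\qquad(1\le k\le T).\tag{4.2}$$

*Under (A), $c$ and $n_0$ do not depend on $\mu$. The same conclusion holds for (1.1), where there is no parameter $\mu$.*

*Proof.* We bound the probability that each implication fails, and then choose the constants.

*Failure of (4.1).* Use Proposition 3.8 with $\ell=k$. On $\Omega$ we have $\|\theta-\theta'\|\le\delta\sqrt{2n}$, and $\sqrt q$ is uniformly continuous on $[0,\bar t]$. For small $\delta$, a failure on $\Omega$ therefore implies, for a nearest pair of net points, the event

$$E^\circ=\Big\{\|P_{k+1}\theta'\|\ge\sqrt n\big(\sqrt{q(\|a^\circ\|^2)}+\varepsilon/2\big)\Big\}.$$

For $l\notin\mathcal I_0$, let $O_l$ consist of $v_l$ and the $l$th row of $H$. Under $\mathbb P^\circ$, the pairs $(\theta_l,O_l)$ are i.i.d. Only the component of the row along $a^\circ$ depends on $\theta_l$, so

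$$\mathbb E^\circ\big[\mathbb E^\circ[\theta_l\mid O_l]^2\big]=q(\|a^\circ\|^2).$$

The projection $P_{k+1}$ is determined by these $O_l$ and by variables independent of the pairs. Lemma 3.7, with $N=n-|\mathcal I_0|\in[n/2,n]$, gives

$$\mathbb P^\circ(E^\circ)\le4\cdot5^{k+1}e^{-c_1n}.\tag{4.3}$$

Here $c_1\in(0,1]$ does not depend on $\delta$ or $\mu$.

*Failure of (4.2).* For (1.1) we have $t_k=\lambda^2r_k$, and there is nothing to prove. For (1.2), use (3.1) to write

$$g_i=\beta_i\zeta_{i-1}+\sqrt{s_i/s_{i-1}}\;g_i',$$

where $g_i'$ is standard Gaussian and independent of the past under $\mathbb P_\mu$. Then

$$\zeta_i=\zeta_{i-1}-d_ig_i',\qquad d_i=\frac{\beta_i}{\sqrt{s_is_{i-1}}},\qquad\sum_{i\le k}d_i^2=\frac1{s_k}-\frac1{s_0}.$$

Define a $T\times T$ matrix by $\Gamma_{ji}=\langle b_j,g_i'\rangle$ for $j<i$, and $\Gamma_{ji}=0$ otherwise. The entries above its diagonal are i.i.d. standard normal, because $b_1,\dots,b_{i-1}$ are orthonormal and are chosen before $g_i'$. For $j\le k$,

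$$\sqrt n\,a_j-\langle b_j,\zeta_k\rangle=\sum_{i\le k}\Gamma_{ji}d_i.$$

Hence

$$\sqrt{nt_k}\le\|Q_k\zeta_k\|+\|\Gamma\|/\sqrt{s_k}.\tag{4.4}$$

Let $\Omega'$ be the event $\|\Gamma\|^2\le\varepsilon^2(1-\bar\rho)n/32$. Using $1/4$-nets of the unit sphere, we get

$$\mathbb P_\mu(\Omega'^c)\le9^{2T}\exp\big(-\varepsilon^2(1-\bar\rho)n/256\big).\tag{4.5}$$

If $\Omega\cap\Omega'$ holds and $r_k\le\bar\rho$, then $s_k\ge(1-\bar\rho)/2$. The last term of (4.4) is then at most $\varepsilon\sqrt n/4$.

Now use Proposition 3.8 with $\ell=k-1$. This is possible because $Q_k$ and $\zeta_k$ are determined before $h_k$ is drawn. Put $\zeta^\circ=(z-G\beta^\circ)/s^\circ$. For a nearest pair of net points, $\|\zeta_k-\zeta^\circ\|\le C\delta\sqrt\Xi$ on $\Omega$. Let $C_3=(C_0+1)/\kappa_0$. By uniform continuity of $\sqrt\Lambda$ on $[0,\bar\rho]$, for small $\delta$ a failure on $\Omega\cap\Omega'$ implies

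$$E^\circ=\Big\{\|Q_k\zeta^\circ\|\ge\sqrt n\big(\sqrt{\Lambda(\|\beta^\circ\|^2)}+\varepsilon/4\big)\Big\}\cup\{\Xi\ge C_3n\}.$$

By (3.4), the second event has $\mathbb P^\circ$-probability at most $e^{-n}$.

For the first event, let $O_i$ consist of $y_i$ and the $i$th row of $G$. By (3.3), the pairs $(\zeta_i^\circ,O_i)$ are i.i.d., and $\zeta_i^\circ$ is centered Gaussian with variance at most $1/(1-\bar\rho)$. Moreover,

$$\mathbb E^\circ\big[\mathbb E^\circ[\zeta_i^\circ\mid O_i]^2\big]=\Psi(\|\beta^\circ\|^2).$$

The projection $Q_k$ is determined by the $O_i$ and by the independent variables $(v,H)$. Lemma 3.7 with $N=m\le\alpha n$ gives (4.3) again, after decreasing $c_1$ independently of $\delta$ and $\mu$.

*Choice of constants.* First choose $\delta\le\delta_0$ small enough for the two reductions above and for $C_1\delta\le c_1/16$. Given $\mu\le\delta$, choose $c$ so that, for large $n$,

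$$(C_2+1)(T+1)\le c_1n/16$$

and the right-hand side of (4.5) is at most $\exp(-\varepsilon^2(1-\bar\rho)n/512)$. By Proposition 3.8 and (4.3), each of the $2T+1$ implications fails on $\Omega\cap\Omega'$ with probability at most $e^{-c_1n/8}$. A union bound gives the claim, with $c_0$ independent of $\mu$. The constants $c$ and $n_0$ depend on $\mu$ only through $C_2$. ∎

**Theorem 4.2.** *Consider model (1.1), or model (1.2) under Assumption 3.2, and let $\varepsilon>0$.*

*(i) There are $c,n_0>0$ such that, for $n\ge n_0$, every first-order method with at most $cn$ rounds satisfies*

$$\mathbb P\Big(\frac1n\|\hat\theta-\theta\|^2<1-\rho_*-\varepsilon\Big)\le e^{-cn}.$$

*(ii) For each fixed $k$ there are $c,n_0>0$ such that, for $n\ge n_0$, every first-order method with $k$ rounds satisfies the same bound with $\rho_{k+1}$ in place of $\rho_*$.*

*Proof.* We first treat (1.1) and the smoothed model. Since $\hat\theta$ lies in the range of $P_{T+1}$,

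$$\|\hat\theta-\theta\|^2/n\ge\|\theta\|^2/n-r_{T+1}.$$

Also, $\|\theta\|^2/n\ge1-\varepsilon/2$ except with exponentially small probability. It is therefore enough to bound $r_{T+1}$.

For (i), we may assume that $\rho_*<1$. Choose $\bar\rho<\min\{1,\rho_*+\varepsilon/2\}$ with $S(\bar\rho)<\bar\rho$. By continuity, there is $\varepsilon'>0$ such that

$$\bar t:=\big(\sqrt{\Lambda(\bar\rho)}+\varepsilon'\big)^2\quad\text{satisfies}\quad\sqrt{q(\bar t)}+\varepsilon'\le\sqrt{\bar\rho}.$$

Apply Proposition 4.1 with $\bar\rho,\bar t,\varepsilon'$. Suppose that $r_k\le\bar\rho$ and $t_k\le\bar t$. Then (4.1) gives $r_{k+1}\le\bar\rho$, and for $k<T$, (4.2) gives $t_{k+1}\le\bar t$. By induction, $r_{T+1}\le\bar\rho<\rho_*+\varepsilon/2$.

For (ii), choose $\bar\rho\in(\rho_{k+1},1)$ and $\bar t=\Lambda(\bar\rho)+1$. Consider the recursion obtained by taking equalities in the conclusions of (4.1) and (4.2), with $\varepsilon'$ in place of $\varepsilon$. As $\varepsilon'\downarrow0$, its first $k+1$ values of $r$ converge to $\rho_1,\dots,\rho_{k+1}$. For small $\varepsilon'$, it thus stays below $(\bar\rho,\bar t)$ and ends below $\rho_{k+1}+\varepsilon/2$. Proposition 4.1 and monotonicity give $r_{k+1}\le\rho_{k+1}+\varepsilon/2$.

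This proves the theorem for (1.1). For (1.2), let $\Delta$ be $n$ times the asserted error bound, which we may assume to be positive. We have found $\delta,c_0'>0$ such that, in the notation of Proposition 3.4,

$$\pi_\mu\le e^{-c_0'n}\qquad\text{for }0<\mu\le\delta,\quad T\le c(\mu)n,\quad n\ge n_0(\mu).$$

Under (A), $c(\mu)$ and $n_0(\mu)$ do not depend on $\mu$. Letting $\mu\downarrow0$ at fixed $n$, Proposition 3.4(i) gives $\pi_0\le e^{-c_0'n}$. Under (B), fix $\mu\le\delta$ with $\alpha\chi(\mu)\le c_0'/4$. Then Proposition 3.4(ii) gives $\pi_0\le e^{-c_0'n/4}$.

Finally, the event $\|\theta\|^2\notin[n/2,2n]$ has exponentially small probability. This completes the proof. ∎

**Remark 4.3.** The theorem applies to both $\hat\theta$ and $-\hat\theta$, so it also bounds the error up to sign. By Example 2.4, the constant in (ii) is attained by Bayes AMP. The constant in (i) is approached by Bayes AMP whenever $\rho_\infty=\rho_*$; see Proposition 2.3(ii).

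One cannot replace $\rho_*$ by $\rho_\infty$ in general. In (1.1) with a centered prior, no side information and $\lambda>1$, we have $\rho_\infty=0$. Yet $O(\log n)$ power iterations give a correlated vector, from which AMP can be started [15].

**Remark 4.4.** Assumption 3.2 cannot be dropped. Let $\Theta$ be uniform on $\{-1,1\}$ and let $y=X\theta$. One product reveals the first row of $X$, and this row together with $y_1$ determines $\theta$ almost surely. However, $\rho_*<1$ for small $\alpha$, by (5.1) below.

## 5. Applications

We now specialize Theorem 4.2 to noiseless compressed sensing and to weak recovery. In both cases $V$ is constant.

### 5.1. Noiseless compressed sensing

Let $y=X\theta$. The threshold of Bayes AMP for this problem [8, 11] is

$$\alpha_{\rm AMP}=\sup_{t>0}\ t\,(1-q(t)).$$

**Corollary 5.1.** *Suppose that the law of $\Theta$ has a nonzero absolutely continuous part. If $\alpha>\alpha_{\rm AMP}$, then $\rho_k\to1$. If $\alpha<\alpha_{\rm AMP}$, there is $c>0$ such that, for large $n$, every first-order method with at most $cn$ rounds has $\|\hat\theta-\theta\|^2\ge cn$ with probability at least $1-e^{-cn}$.*

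*Proof.* Here $\Psi(\rho)=1/(1-\rho)$. With $t=\alpha/(1-\rho)\in[\alpha,\infty)$, we have

$$S(\rho)-\rho=\frac{\alpha-t(1-q(t))}{t}.\tag{5.1}$$

If $\alpha>\alpha_{\rm AMP}$, this is always positive. If $\alpha<\alpha_{\rm AMP}$, some $t$ satisfies $t(1-q(t))>\alpha$, and necessarily $t>\alpha$. Thus $\rho_*<1$, and Theorem 4.2 applies under (A). ∎

For example, let $\Theta$ be $N(0,1/p)$ with probability $p$, and zero otherwise. If $\alpha>p$, then $\|\theta\|_0<m$ with high probability. In that case $\theta$ is almost surely the unique sparsest solution of $Xx=y$, so $n$ products and exhaustive search recover it. For $p<\alpha<\alpha_{\rm AMP}$, the number of products needed for recovery is therefore exactly of order $n$.

This interval is nonempty for small $p$. Indeed, take $t=Lp$ with $L$ fixed. As $p\downarrow0$, the posterior probability that $\Theta\ne0$ tends to zero at every value of the observation. Dominated convergence gives $q(Lp)\to0$, and hence $\alpha_{\rm AMP}/p\to\infty$.

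The lower bound covers smoothing gradient methods for $\ell_p$-type penalties, with any line search and any rule for the smoothing parameter, as long as they use at most $cn$ products in total.

### 5.2. Weak recovery

Let $Z\sim N(0,1)$ and $Y\sim\mathsf K(\cdot\mid Z)$.

**Corollary 5.2.** *Let $\mathbb E\Theta=0$. For (1.1), suppose that $\lambda<1$. For (1.2), suppose that Assumption 3.2 holds and that*

$$\mathbb E[Z\mid Y]=0,\qquad\alpha\,\mathbb E\big[(\mathbb E[Z^2\mid Y]-1)^2\big]<1.\tag{5.2}$$

*Then for every $\varepsilon\in(0,1)$ there is $c>0$ such that, for large $n$, every first-order method with at most $cn$ rounds satisfies $|\langle\hat\theta,\theta\rangle|\le\varepsilon\|\hat\theta\|\|\theta\|$ with probability at least $1-e^{-cn}$.*

*Proof.* By (2.1) and (2.2),

$$q(t)=t+o(t),\qquad\Psi(\rho)=\rho\,\mathbb E\big[(\mathbb E[Z^2\mid Y]-1)^2\big]+o(\rho).$$

Thus $S(\rho)<\rho$ for small $\rho>0$, and $\rho_*=0$. Suppose that the correlation exceeds $\varepsilon$ and that $\|\theta\|^2/n$ is sufficiently close to $1$. Then one of the vectors $\pm\varepsilon\sqrt n\,\hat\theta/\|\hat\theta\|$ has squared error less than $n(1-\varepsilon^2/2)$. By Theorem 4.2, this has exponentially small probability. ∎

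The boundary in (5.2) is the threshold of the best spectral estimators [14, 18]. If the generative exponent of [7] is at least three, then (5.2) holds for every $\alpha$. For sufficiently sparse priors in (1.1), weak recovery is statistically possible at some $\lambda<1$ [12, 19]. Corollary 5.2 shows that it then requires a number of products of order $n$.

## 6. Concluding remarks

We have shown that state evolution bounds the accuracy of all first-order methods for (1.1) and (1.2) for up to a linear number of iterations, with no regularity condition on the updates. The proof compares the responses with Gaussian smoothings of the signal, and a sub-consistency property transfers the bound to noiseless observations.

The result is a lower bound on matrix–vector products. It does not cover polynomial-time algorithms that read the whole matrix, such as the lattice methods that solve some noiseless problems [20]. We have not determined the best constant $c$, and the proof uses that the matrices are Gaussian. Extending it to other matrices with independent entries remains open.
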